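\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Blow-up limits of the Keller-Segel system]{Every critical configuration is a blow-up limit of the Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the planar parabolic-elliptic Keller-Segel system, blow-up limits at first time singularities and blow-down limits of ancient solutions are known to be sums of Dirac measures placed at a critical point of a renormalized energy. We prove the converse. Every critical point, with any number of particles and with no symmetry or nondegeneracy assumption, is the blow-up limit of a smooth solution and the blow-down limit of an ancient solution. We also prove the blow up statement for the Neumann problem in any smooth bounded domain, at any interior point and, for configurations compatible with reflection, at any boundary point.
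\end{abstract}
\keywords{Keller-Segel system; collision of bubbles; renormalized energy; ancient solution; boundary blow up.}
\subjclass[2020]{35K58, 35B44, 35B33.}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{First time singularities}
In this paper we determine the set of all blow-up limits of the Keller-Segel system
\begin{equation}\label{KS}
u_t=\Delta u-\dv(u\nabla v),\qquad \nabla v(x,t)=-\frac1{2\pi}\int_{\R^2}\frac{x-y}{|x-y|^2}u(y,t)dy.
\end{equation}
Solutions are nonnegative and have finite mass. Both the system and the mass are preserved by the scaling $u^\lambda(x,t):=\lambda^2u(\lambda x,\lambda^2t)$.

The renormalized energy of $N\geq1$ distinct points in $\R^2$ is
\[\W(p_1,\dots,p_N):=-\frac14\sum_j|p_j|^2+4\sum_{j<k}\log|p_j-p_k|,\]
where each pair is counted once. Thus $P=(P_1,\dots,P_N)$ is a critical point if and only if
\begin{equation}\label{critical}
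\frac{P_j}2=4\sum_{k\neq j}\frac{P_j-P_k}{|P_j-P_k|^2},\qquad j=1,\dots,N.
\end{equation}
Our starting point is the following result of Chen-Li-Wang \cite{CLW}, which goes back in large part to Suzuki \cite{Suzuki}.

\begin{thm}[Suzuki, Chen-Li-Wang]\label{thm necessary}
Let $t=0$ be the first blow up time of $u$ and let the origin be a blow up point. Then the mass concentrating there is $8\pi N$ for some $N\in\mathbb N$, and every sequence $\lambda\to0$ has a subsequence along which
\begin{equation}\label{limit}
u^\lambda(x,t)dx\rightharpoonup8\pi\sum_{j=1}^N\delta_{\sqrt{-t}P_j}\qquad\text{for all }t<0,
\end{equation}
where $P$ is a critical point of $\W$.
\end{thm}

This leaves open which critical points actually occur. Solutions with $N=1$ were constructed by Herrero-Vel\'azquez \cite{HV}, Rapha\"el-Schweyer \cite{RS}, Collot-Ghoul-Masmoudi-Nguyen \cite{CGMN1} and Buseghin-D\'avila-del Pino-Musso \cite{BDPM}. Radial solutions are classified in Mizoguchi \cite{Miz} and Buseghin-Collot \cite{BC}. Collisions of several bubbles were predicted by Seki-Sugiyama-Vel\'azquez \cite{SSV} through formal asymptotics. The only rigorous construction of a collision that we know in the literature is due to Collot-Ghoul-Masmoudi-Nguyen \cite{CGMN2}, for $N=2$ and solutions even in both variables.

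Our main result says that \eqref{critical} is the only restriction.

\begin{thm}\label{thm blow up}
Let $N\geq1$, let $P$ be any critical point of $\W$, and let $\varepsilon>0$. There is a smooth solution of \eqref{KS} on $\R^2\times[t_0,0)$ for some $t_0<0$, with $u(\cdot,t_0)\in C_0^\infty(\R^2)$ and mass less than $8\pi N+\varepsilon$, such that:
\begin{description}
\item[(i) Blow up] $u$ blows up at $t=0$, only at the origin, and the mass concentrating there is $8\pi N$;
\item[(ii) Blow-up limit] \eqref{limit} holds as $\lambda\to0$, without passing to a subsequence;
\item[(iii) Rate] there are $d,\gamma>0$ such that, with $D_j(t):=\sqrt{-t}\,B_d(P_j)$,
\[\Big|\int_{D_j(t)}u\,dx-8\pi\Big|+\int_{D_j(t)}\Big|\frac x{\sqrt{-t}}-P_j\Big|^2u\,dx\leq e^{-\gamma\sqrt{|\log(-t)|}}.\]
\end{description}
\end{thm}

Hence \emph{a configuration is a blow-up limit if and only if it is a critical point of $\W$.}

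\begin{rmk}
\begin{enumerate}
\item Solutions of \eqref{critical} are the rigidly rotating configurations of $N$ identical point vortices, see \cite{crystals}. They include the regular $N$-gon of radius $2\sqrt{N-1}$, the zeros of the $N$-th Hermite polynomial multiplied by $2\sqrt2$, and many nested polygons. Solutions without any symmetry were found numerically by Aref-Vainchtein \cite{AV}.
\item Critical points can be degenerate even modulo rotations; the regular heptagon is the classical example. They are covered by the theorem, which does not even require $P$ to be isolated modulo rotations.
\item For $N=2$, \cite{CGMN2} also gives the profile of each bubble and the sharp exponent in its scale. We do not address these two questions, and our $\gamma$ is not optimal.
\end{enumerate}
\end{rmk}

\subsection{Ancient solutions}
A smooth solution of \eqref{KS} on $\R^2\times(-\infty,0]$ is called ancient. It is proved in \cite{CLW} that its mass is $8\pi N$, and that \eqref{limit} holds along subsequences of $\lambda\to+\infty$, again with $P$ critical. The stationary bubbles are examples with $N=1$. We know of no earlier example with $N\geq2$.

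\begin{thm}\label{thm ancient}
For every $N\geq1$ and every critical point $P$ of $\W$, there is a positive ancient solution of \eqref{KS} with mass $8\pi N$ for which \eqref{limit} holds as $\lambda\to+\infty$.
\end{thm}

So the blow-down limits of ancient solutions are also exactly the critical points of $\W$.

\subsection{Boundary blow up points}
Let $\Omega\subset\R^2$ be a smooth bounded domain, and consider
\begin{equation}\label{Neumann}
\left\{\begin{aligned}
&u_t=\Delta u-\dv(u\nabla v),\quad-\Delta v+v=u&&\text{in }\Omega,\\
&\partial_\nu u=\partial_\nu v=0&&\text{on }\partial\Omega.
\end{aligned}\right.
\end{equation}
In the last section of \cite{CLW}, blow-up limits at a boundary point are reduced by even reflection to critical points of $\W$ that are symmetric about the tangent line. All of these occur.

\begin{thm}\label{thm boundary}
Let $x_0\in\overline\Omega$ and let $P$ be a critical point of $\W$. If $x_0\in\Omega$, put $\mathbb H:=\R^2$. If $x_0\in\partial\Omega$, put $\mathbb H:=\{y:y\cdot\nu(x_0)<0\}$ and assume that $\{P_1,\dots,P_N\}$ is symmetric about $\partial\mathbb H$. Then there is a positive classical solution of \eqref{Neumann} on an interval $(t_0,0)$ which blows up at $t=0$, only at $x_0$, such that for all $t<0$, as $\lambda\to0$,
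\[\lambda^2u(x_0+\lambda x,\lambda^2t)dx\rightharpoonup8\pi\sum_{P_j\in\mathbb H}\delta_{\sqrt{-t}P_j}+4\pi\sum_{P_j\in\partial\mathbb H}\delta_{\sqrt{-t}P_j}.\]
The mass concentrating at $x_0$ is $8\pi N$ if $x_0\in\Omega$, and $4\pi N$ if $x_0\in\partial\Omega$.
\end{thm}

Placing the Hermite configuration on the tangent line, we see that every positive multiple of $4\pi$ can collapse at every boundary point. Placing the pair $N=2$ on the normal line gives an interior bubble that reaches the boundary exactly at the blow up time.

\subsection{Idea of the proof}
We use no approximate solution and no spectral theory of bubbles. In self-similar variables we follow only a few integrals of the solution near each $P_j$: the excess of mass over $8\pi$, and the first and second moments. Their evolution is computed by symmetrization of test functions, as in \cite{SS,Suzuki,CLW}. Three facts allow us to close these equations.

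First, the evolution of the fourth moment contains a nonnegative term that vanishes only on measures supported by a line. Together with the $8\pi$ phenomenon of \cite{CLW}, this makes the nonlinear errors negligible on average in time. Second, mass leaks from the bubbles at a rate at least proportional to $w/|\log w|$, where $w$ is the size of their second moments. This gives the decay $e^{-\gamma\sqrt{|\log(-t)|}}$, which is fast enough to treat the kernel of $D^2\W(P)$ as if it were unstable. Third, a monotonicity property prevents a bubble from collapsing before the collision.

The finitely many unstable quantities are then fixed by a degree argument. Topological shooting of this kind is familiar from Bricmont-Kupiainen \cite{BK} and Merle-Zaag \cite{MZ}.

\medskip
{\bf Notations:}
\begin{itemize}
\item $\jp y:=1+|y|$, $x\wedge y:=x_1y_2-x_2y_1$, and $K(x):=x/|x|^2$. We often use $|K(x)-K(y)|=|x-y|/(|x||y|)$.
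\item $\chi:[0,\infty)\to[0,1]$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\item Weak convergence of measures is tested on compactly supported continuous functions.
\end{itemize}

Section \ref{sec tools} collects the tools. Sections \ref{sec setting}-\ref{sec core} contain the estimates for solutions close to $8\pi\sum_j\delta_{P_j}$, and Section \ref{sec shooting} contains the degree argument. Theorems \ref{thm blow up} and \ref{thm ancient} are proved in Section \ref{sec proofs}, and Theorem \ref{thm boundary} in Section \ref{sec boundary}.

\section{Basic tools}\label{sec tools}

We use the standard local theory for \eqref{KS} and \eqref{Neumann}, see \cite{Suzuki,Wei}. Nontrivial, bounded, continuous and integrable data generate a unique maximal solution. It is smooth and positive after the initial time, and its mass is constant. The maximal time is lower semicontinuous in the data, and on smaller time intervals the solution depends continuously on the data, with values in $C_tL^1_x$.

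For bounded $\psi\in C^{1,1}(\R^2)$ let
\begin{gather*}
\Theta_\psi(x,y):=K(x-y)\cdot[\nabla\psi(x)-\nabla\psi(y)],\\
\Q_\psi(u):=\int u\Delta\psi-\frac1{4\pi}\iint\Theta_\psi(x,y)u(x)u(y)dxdy.
\end{gather*}
A solution of \eqref{KS} with mass at most $M$ satisfies
\begin{equation}\label{symmetrization}
\frac d{dt}\int\psi u=\Q_\psi(u),\qquad|\Q_\psi(u)|\leq C(M+M^2)\|D^2\psi\|_\infty.
\end{equation}
The kernel $\Theta_\psi$ is $0$ for affine $\psi$ and is $2$ for $\psi=|x|^2$. For $\psi=|x|^4$ it equals $2|x|^2+2|y|^2+2((x+y)\cdot e)^2$, where $e=(x-y)/|x-y|$. Hence
\begin{equation}\label{quartic}
\Theta_{|x|^4}(x,y)=4|x|^2+4|y|^2+4x\cdot y-8\frac{(x\wedge y)^2}{|x-y|^2}.
\end{equation}

We quote two results.

\begin{thm}[\cite{SS,Suzuki}]\label{thm collapse}
Let $u$ solve \eqref{KS} with data in $C_0^\infty$, or let $u$ solve \eqref{Neumann}. If the maximal time $T$ is finite, then the blow up set $\mathcal S$ is finite and nonempty, $u$ extends smoothly to $t=T$ outside $\mathcal S$, and
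\[u(x,t)dx\rightharpoonup u(x,T)dx+\sum_{a\in\mathcal S}m_a\delta_a\quad\text{as }t\to T.\]
Here $m_a\geq8\pi$ at interior points and $m_a\geq4\pi$ at boundary points.
\end{thm}

By the strong maximum principle, $u(\cdot,T)>0$ outside $\mathcal S$. The next statement is \cite[Theorem 1.1]{CLW}, in the form in which it is applied there to solutions on the whole plane. We need it only for Theorem \ref{thm ancient}.

\begin{thm}[\cite{CLW}]\label{thm compactness}
Let $u_n$ be smooth solutions of \eqref{KS} on an open time interval, with bounded masses. Along a subsequence, $u_n(x,t)dx\rightharpoonup\mu_t$ for every $t$. Each atom of $\mu_t$ has mass $8\pi$, the set $\Sigma$ of all atoms is closed in space-time, and outside $\Sigma$ the limit is a smooth solution of the first equation in \eqref{KS}, with $\nabla v$ generated by $\mu_t$.
\end{thm}

We also need a variant for approximate solutions. Its first part follows the second moment argument of \cite[Section 5]{CLW}.

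\begin{lem}\label{lem line}
Let $U_n(\tau)$, $\tau\in[-1,0]$, be nonnegative functions on $\R^2$ with bounded masses. Assume that $\frac d{d\tau}\int\psi U_n-\Q_\psi(U_n)\to0$ uniformly in $\tau$ for each $\psi\in C_0^\infty$, and that $U_n(0)dx\rightharpoonup\mu$. Then
\begin{enumerate}
\item every atom of $\mu$ has mass at least $8\pi$;
\item if $\mu\neq0$ is supported by a line, then $\mu$ has an atom.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose $\mu(\{0\})=m\in(0,8\pi)$. Given a small $\eta>0$, choose $r<1$ with $\mu(B_{3r/\eta}\setminus\{0\})\leq\eta^2$. Apply the bound in \eqref{symmetrization} to cut-off functions. For $n$ large and $-\eta r^2\leq\tau\leq0$, it shows that $U_n(\tau)$ has mass $m+O(\eta)$ in $B_r$ and mass $O(\eta)$ in $B_{r/\eta}\setminus B_r$.

Let $\psi=|x|^2\chi(|x|/r)$. Then $\Delta\psi$ and $\Theta_\psi$ are bounded independently of $r$, $\Theta_\psi=2$ on $B_r\times B_r$, and $\Theta_\psi=O(\eta)$ if one of the points is outside $B_{r/\eta}$. So for these $\tau$,
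\[\Q_\psi(U_n)=4m-\frac{m^2}{2\pi}+O(\eta)\geq c>0,\]
with $c$ independent of $\eta$. Integrating, we get
\[0\leq\limsup_n\int\psi U_n(-\eta r^2)\leq4r^2\eta^2-c\eta r^2,\]
which is false for small $\eta$.

(2) Suppose $\mu$ has no atom and is supported by $\{x_2=0\}$. Let $\psi=x_2^2\chi(|x|/R)$, with $R$ so large that $c:=\int\chi(|x|/R)d\mu>0$. The kernel $\Theta_\psi$ is bounded, continuous off the diagonal, and tends to $0$ at infinity. It vanishes at pairs of distinct points of the line, and $\mu\otimes\mu$ does not charge the diagonal. If $\tau_n\to0$, then $U_n(\tau_n)dx\rightharpoonup\mu$, and therefore $\Q_\psi(U_n(\tau_n))\to2c$. The same holds along subsequences. Hence there is $\tau_0>0$ such that $\frac d{d\tau}\int\psi U_n\geq c$ on $[-\tau_0,0]$ for $n$ large. Since $\int\psi U_n(0)\to0$ and $\psi\geq0$, this is impossible.
\end{proof}

\section{Setting}\label{sec setting}

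Fix a critical point $P$ of $\W$, and fix $d\in(0,1/2]$ such that
\begin{equation}\label{choice of d}
32d\sum_{k\neq j}|P_j-P_k|^{-1}\leq1\quad\text{for all }j.
\end{equation}
For $j=1,\dots,N$ put $r_j:=|y-P_j|$, $D_j:=B_d(P_j)$ and $\chi_j:=\chi(r_j/d)$. Let
\[D_0:=\R^2\setminus(D_1\cup\dots\cup D_N),\qquad\varrho:=\min\{d,r_1,\dots,r_N\}.\]

We work in the self-similar variables
\begin{equation}\label{variables}
y=\frac x{\sqrt{-t}},\qquad s=-\log(-t),\qquad z(y,s)=-t\,u(x,t).
\end{equation}
The quantities to be followed are
\begin{gather*}
m_j:=\int_{D_j}z,\qquad a_j:=m_j-8\pi,\qquad\xi_j:=\int\chi_j(y-P_j)z,\qquad I_j:=\int_{D_j}r_j^2z,\\
M_n:=\int\frac{\varrho^n}{\jp y}z,\qquad\cN:=\sum_j(|a_j|+I_j)+M_4.
\end{gather*}
We write $\xi=(\xi_1,\dots,\xi_N)$ and $\|\psi\|:=\sup\big(\jp y|\psi|+\jp y^2|\nabla\psi|+\jp y^3|D^2\psi|\big)$.

Until the end of Section \ref{sec core}, $z\in C([s_0,S];L^1(\R^2))$ is nonnegative with mass at most $M$, $w$ is a positive $C^1$ function on $[s_0,S]$, and we assume the following.
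\begin{description}
\item[(H1)] For $s>s_0$ and all test functions with $\|\psi\|<\infty$,
\[\Big|\frac d{ds}\int\psi z-\int\Big(\partial_s\psi+\frac y2\cdot\nabla\psi\Big)z-\Q_\psi(z)\Big|\leq w^2\|\psi\|.\]
\item[(H2)] $|w'|\leq w/8$ and $\cN\leq w\leq w_*$ on $[s_0,S]$, where $w_*$ is small.
\end{description}
For solutions of \eqref{KS} the left side in (H1) is zero. The error term is needed only in Section \ref{sec boundary}.

Constants depend only on $P$, $d$ and $M$. By $o(1)$ we denote a quantity tending to $0$ as $w_*\to0$, uniformly in $z$, $w$, $s_0$ and $S$. We put $\ell:=\log(1/w)$. By (H2) and the Cauchy-Schwarz inequality,
\begin{equation}\label{sizes}
\int_{D_0}\frac z{\jp y}\leq CM_4,\qquad M_3\leq M_2\leq Cw,\qquad M_1+|\xi|\leq C\sqrt w.
\end{equation}

Replacing the mass in each $D_k$ by $8\pi\delta_{P_k}$ leads to the operator
\[L:=\Delta+b\cdot\nabla,\qquad b(y):=\frac y2-4\sum_kK(y-P_k).\]
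Near $P_j$ we write $L=L_j+\beta_j\cdot\nabla$, where
\[L_j:=\Delta-\frac4{r_j}\partial_{r_j},\qquad\beta_j(y):=\frac y2-4\sum_{k\neq j}K(y-P_k).\]
Equation \eqref{critical} says that $\beta_j(P_j)=0$, so $\beta_j=O(r_j)$ in $D_j$. The next lemma measures the error made in this replacement.

\begin{lem}[Linearization]\label{lem linearization}
Let $\omega\geq0$ be nondecreasing, with $\omega(2r)\leq4\omega(r)$. Let $\psi$ be smooth, with
\[|\nabla\psi|\leq\varrho^3\omega(\varrho)\jp y^{-2},\qquad|D^2\psi|\leq\varrho^2\omega(\varrho)\jp y^{-3}.\]
Put $M_\omega:=\int\varrho\,\omega(\varrho)\jp y^{-1}z$ and
\[\Gamma(x,y):=\Theta_\psi(x,y)-\sum_{k=1}^N\big[1_{D_k}(y)\Theta_\psi(x,P_k)+1_{D_k}(x)\Theta_\psi(P_k,y)\big].\]
Then
\begin{equation}\label{kernel bound}
|\Gamma(x,y)|\leq C\frac{\varrho(x)\varrho(y)}{\jp x\jp y}\big[\omega(\varrho(x))+\omega(\varrho(y))\big],
\end{equation}
and
\begin{equation}\label{linearization}
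\begin{aligned}
\int\frac y2\cdot\nabla\psi\,z+\Q_\psi(z)&=\int zL\psi-\frac1{4\pi}\iint\Gamma\,z(x)z(y)+O(wM_\omega)\\
&=\int zL\psi+O\big((M_1+w)M_\omega\big).
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
Since $\nabla\psi(P_k)=0$, we have $\Theta_\psi(x,P_k)=K(x-P_k)\cdot\nabla\psi(x)$, and so
\begin{equation}\label{one point}
|\Theta_\psi(x,P_k)|\leq\varrho(x)^2\omega(\varrho(x))\jp x^{-2}.
\end{equation}
The first line of \eqref{linearization} now follows from $m_k/(2\pi)=4+O(w)$, and the second from \eqref{kernel bound}.

To prove \eqref{kernel bound}, assume $\varrho(y)\leq\varrho(x)$. The terms $1_{D_k}(x)\Theta_\psi(P_k,y)$ satisfy the bound by \eqref{one point}.

{\bf Case 1: $\varrho(y)\geq\varrho(x)/2$.} By \eqref{one point}, only $\Theta_\psi(x,y)$ remains to be estimated. Let $c$ be a small constant. If $|x-y|\geq c\varrho(x)\max\{\jp x,\jp y\}$, use the bound on $\nabla\psi$. Otherwise, on the segment $[x,y]$ we have $\varrho\leq2\varrho(x)$, and $\jp\cdot$ is comparable to both $\jp x$ and $\jp y$. Then use the bound on $D^2\psi$.

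{\bf Case 2: $\varrho(y)<\varrho(x)/2$.} Now $y\in D_k$ for some $k\geq1$, and $|x-y|\geq|x-P_k|/2\geq c\varrho(x)\jp x$. In the identity
\[\Theta_\psi(x,y)-\Theta_\psi(x,P_k)=\nabla\psi(x)\cdot[K(x-y)-K(x-P_k)]-\nabla\psi(y)\cdot K(x-y),\]
the bracket has length at most $2\varrho(y)/\varrho(x)^2$. Both terms therefore satisfy the bound.
\end{proof}

\section{Moment calculations}\label{sec moments}

\subsection{First and second moments}
Write $(y-P_j)\cdot\beta_j=r_j^2/2+H_j$, that is,
\[H_j(y):=(y-P_j)\cdot\Big(\frac{P_j}2-4\sum_{k\neq j}K(y-P_k)\Big).\]
This function is harmonic near the support of $\chi_j$, and $H_j=O(r_j^2)$ by \eqref{critical}. Define
\[V_j:=32\pi+\int\chi_j\Big(r_j^2+\frac12r_j^2H_j-4\Big)z=I_j-4a_j+O(M_4).\]

\begin{lem}\label{lem moments}
With the symmetric matrix $\mathcal A:=-D^2\W(P)$,
\begin{align}
\Big(\int\chi_jz\Big)'&=O(M_4+w^2),\label{mass equation}\\
\xi'&=\mathcal A\xi+O(w),\label{position equation}\\
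V_j'&=V_j+O(M_4+M_1^2+w^{3/2}).\label{virial equation}
\end{align}
\end{lem}
\begin{proof}
Let $f$ be a polynomial with bounded coefficients and $D^2f=2e\,\mathrm{Id}$. The kernel $\Theta_{\chi_jf}$ equals $2e$ on $D_j\times D_j$, and is $O(\jp y^{-1})$ everywhere. So (H1) gives
\begin{equation}\label{polynomial}
\frac d{ds}\int\chi_jfz=-\frac{e\,m_ja_j}{2\pi}+\int_{D_j}\nabla f\cdot F_j\,z+O\Big(\int_{D_0}\frac z{\jp y}\Big)+O(w^2),
\end{equation}
where the last term is absent for solutions of \eqref{KS}, and
\[F_j(x):=\frac x2-\frac1{2\pi}\sum_{k\neq j}\int_{D_k}K(x-y)z(y)dy.\]
Taking $f=1$ gives \eqref{mass equation}. By Taylor expansion at the points $P_k$, for $x\in D_j$,
\[F_j(x)=\beta_j(x)+\frac1{2\pi}\sum_{k\neq j}DK(x-P_k)\xi_k+O(w)=\beta_j(x)+O(M_1+w).\]
Take for $f$ the components of $y-P_j$ and expand at $P_j$. Using \eqref{sizes} we get
\[\xi_j'=\frac{\xi_j}2-4\sum_{k\neq j}DK(P_j-P_k)(\xi_j-\xi_k)+O(w),\]
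which is \eqref{position equation}. Taking $f=r_j^2$ gives
\[\frac d{ds}\int\chi_jr_j^2z=-4a_j+I_j+2\int_{D_j}H_jz+O(M_4+M_1^2+w^{3/2}).\]
Since $H_j$ is harmonic, $L_j(r_j^2H_j)=-4H_j$. Thus $\psi:=\chi_j(r_j^2H_j/2-4)$ satisfies $L\psi=-2H_j+O(r_j^4)$ in $D_j$. Lemma \ref{lem linearization} with constant $\omega$ yields
\[\frac d{ds}\int\psi z=-2\int_{D_j}H_jz+O(M_4+M_1^2+w^{3/2}).\]
The sum of the last two identities is \eqref{virial equation}.
\end{proof}

\subsection{Loss of mass}
The next three functionals describe how mass travels from the points $P_j$ to infinity.

\begin{lem}\label{lem three}
There are functions $X,A,Y$ of $s$ with
\[C^{-1}M_4\leq X\leq CM_4,\qquad A=\sum_ja_j+O(M_4),\qquad0\leq Y\leq C\ell M_4,\]
which satisfy
\begin{align}
X'&\leq-\tfrac14X+C(M_1^2+w^{3/2}),\label{X}\\
A'&\leq-cM_4+Cw^{3/2},\label{A}\\
Y'&\geq8\sum_jI_j-C\big(\sqrt w\,M_1+\ell M_4+w^{3/2}\big).\label{Y}
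\end{align}
\end{lem}
\begin{proof}
Let $R$ be a large constant, with the supports of all $\chi_j$ in $B_R$. Note that $b\cdot y=|y|^2/2+O(1)$ at infinity.

{\bf Step 1. Construction of $X$.} Let $\psi_0:=e^{-|y|^2/4}\prod_kr_k^4$. (For $N=2$, a weight of this kind is used for the outer problem in \cite{CGMN2}.) Since $\nabla\log\psi_0=-b$, away from the points $P_k$ we have
\[L\psi_0=\psi_0\Delta\log\psi_0=-\psi_0.\]
Also $L|y|^{-1}\leq-\frac14|y|^{-1}$ outside $B_R$. So for a small $\varepsilon_0>0$, the function
\[\psi:=\psi_0+\varepsilon_0\big(1-\chi(|y|/R)\big)|y|^{-1}\]
satisfies $L\psi\leq-\psi/4$. It is comparable to $\varrho^4/\jp y$. Put $X:=\int\psi z$ and apply Lemma \ref{lem linearization} with constant $\omega$.

{\bf Step 2. Construction of $A$.} We construct a smooth function $h$, equal to $R/|y|$ near infinity, with $h-1$ vanishing to order six at each $P_j$, such that
\begin{equation}\label{h}
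Lh\leq-c\varrho^4/\jp y.
\end{equation}
Then $A:=\int hz-8\pi N$ satisfies \eqref{A}, by Lemma \ref{lem linearization} with $\omega(r)=Cr^2$ and by \eqref{sizes}.

Fix a smooth function $\eta$ with $\eta=1$ on $[0,1]$, $\eta'<0$ on $(1,\infty)$, $\eta''\leq0$ on $[1,3/2]$, and $\eta(\tau)=1/\tau$ for $\tau\geq2$. Let $h_0:=\eta(\tau)$ with $\tau=|y|/R$. For $R$ large,
\[Lh_0\leq R^{-2}\eta''(\tau)+\tfrac14\tau\eta'(\tau)\leq\tfrac18\tau\eta'(\tau).\]
So $Lh_0\leq0$ everywhere, and $Lh_0\leq-c/|y|$ outside $B_{2R}$.

Next let $\Psi:=|y|^2+\sum_k\log r_k^2$. Away from the points $P_k$, $\Delta\Psi=4$ and $b=\frac92y-2\nabla\Psi$. If $n\geq3$ is a large integer, then in $B_{2R}$
\[Le^{n\Psi}=ne^{n\Psi}\Big((n-2)|\nabla\Psi|^2+\frac92y\cdot\nabla\Psi+4\Big)\geq e^{n\Psi}.\]
Finally, $Lr_j^6=12r_j^4+O(r_j^6)\geq r_j^4$ in a neighborhood of $P_j$. Hence
\[h:=h_0-\varepsilon_1\chi\Big(\frac{|y|}{2R}\Big)e^{n\Psi}-\varepsilon_2\sum_j\chi_jr_j^6\]
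satisfies \eqref{h}, if we choose first $\varepsilon_1>0$ and then $\varepsilon_2>0$ small.

{\bf Step 3. Construction of $Y$.} Let $g(r):=\log(1+r^2/w)$, $\psi:=\sum_j\chi_jr_j^4g(r_j)$ and $Y:=\int\psi z$. The function $r\partial_rg=2r^2/(r^2+w)$ is increasing. So with $r=r_j$,
\[L_j(r^4g)=r^2\big[(r\partial_r)^2g+4r\partial_rg\big]\geq\frac{8r^4}{r^2+w}\geq8r^2-4r\sqrt w.\]
The terms $\partial_s\psi$ and $\beta_j\cdot\nabla\psi$, and the integral of $zL\psi$ over $D_0$, contribute $O(\ell M_4)$. Also $\|\psi\|\leq C\ell$. Lemma \ref{lem linearization} applies with $\omega=Cg$. Since $g(r)\leq r/\sqrt w$, we have $M_\omega\leq CM_2/\sqrt w\leq C\sqrt w$. This gives \eqref{Y}.
\end{proof}

\subsection{A monotonicity property}
Let $\varphi(x):=(1-|x|^2)_+^2$, the test function of Biler-Cie\'slak-Karch-Zienkiewicz \cite{BCKZ}, and let $\varphi_q(y):=\varphi((y-q)/d)$. We maximize over the center, and define
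\[G_j:=\frac{d^2}2\Big(\max_{q\in\overline{D_j}}\int\varphi_qz-8\pi\Big).\]

\begin{lem}\label{lem G}
\begin{enumerate}
\item $G_j=\frac{d^2}2a_j-I_j+O(M_4+|\xi|^2+w^2)$.
\item Suppose $z$ comes from a solution of \eqref{KS}. If $G_j(S)\leq0$, then $G_j\leq0$ on $[s_0,S]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $\int\varphi_qz=8\pi\varphi_q(P_j)+O(\sqrt w)$, any maximizer satisfies $q=P_j+o(1)$. For such $q$,
\[\varphi_q(y)-\varphi_{P_j}(y)=\varphi_q(P_j)-1+\nabla\varphi_q(P_j)\cdot(y-P_j)+O(|q-P_j|r_j^2).\]
Therefore
\[0\leq\int(\varphi_q-\varphi_{P_j})z\leq-c|q-P_j|^2+C|q-P_j|(|\xi|+w)\leq C(|\xi|+w)^2.\]
It remains to note that $\int\varphi_{P_j}z=m_j-2I_j/d^2+O(M_4)$.

(2) Consider a time $s>s_0$ at which $G_j\geq0$, and let $q$ be a maximizer. Put
\[U(x):=d^2z(q+d\,x),\qquad m:=\int_{B_1}U=8\pi+o(1),\qquad I:=\int_{B_1}|x|^2U=o(1).\]
Since $\varphi\leq1-|x|^2$ in $B_1$, we have $m-8\pi\geq I$. Since $q$ is an interior maximizer,
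\begin{equation}\label{centering}
\int U\nabla\varphi=0,\qquad\text{and hence}\qquad\Big|\int_{B_1}xU\Big|=\Big|\int_{B_1}|x|^2xU\Big|\leq I.
\end{equation}
With $q$ frozen, \eqref{centering} gives
\[d^2\frac d{ds}\int\varphi_qz=\Q_\varphi(U)+\frac{d^2}2\int x\cdot\nabla\varphi\,U\geq\Q_\varphi(U)-\frac I2.\]

In $B_1$ we have $\Delta\varphi=-8+16|x|^2$. By \eqref{quartic}, $\Theta_\varphi\leq-4+4|x|^2+4|y|^2+4x\cdot y$ on $B_1\times B_1$. So the linear term and the pairs in $B_1\times B_1$ contribute to $\Q_\varphi(U)$ at least
\[\frac1\pi(m-8\pi)(m-2I)-\frac1\pi I^2\geq7I.\]
By \eqref{centering}, the remaining pairs contribute
\[-\frac1{2\pi}\int_{|y|>1}\int_{|x|<1}\nabla\varphi(x)\cdot[K(x-y)-K(-y)]U(x)U(y)dxdy.\]
As $1-|x|^2\leq2|x-y|$, the kernel here is bounded by $8|x|^2/|y|$. By \eqref{choice of d},
\[\frac4\pi\int_{|y|>1}\frac U{|y|}=32d\sum_{k\neq j}|P_j-P_k|^{-1}+o(1)\leq1+o(1).\]
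Altogether,
\begin{equation}\label{gain}
\Q_\varphi(U)\geq(6-o(1))I.
\end{equation}
So the lower right Dini derivative of the continuous function $G_j$ is nonnegative whenever $G_j\geq0$. If $G_j$ is positive at some time, it is therefore nondecreasing afterwards, and $G_j(S)>0$.
\end{proof}

\section{Concentration of the cores}\label{sec core}

By \eqref{sizes}, the error $M_1^2$ in \eqref{virial equation} and \eqref{X} could be as large as the main terms. We show that this is not so on average. In this section we assume in addition
\begin{description}
\item[(H3)] $|\xi|\leq w^{2/3}$ on $[s_0,S]$, and $M_4(s_0)\leq w(s_0)^{3/2}$.
\end{description}

\begin{prop}\label{prop core}
Let $J\subset[s_0,S]$ be an interval of length at most $1$, and let $\bar w:=\max_Jw$. Then $\int_JM_1^2ds=o(\bar w)$, uniformly in $J$.
\end{prop}
\begin{proof}
Note that $w$ is comparable to $\bar w$ on $J$. For each $j$ let
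\[\mathcal D_j(s):=\iint_{|x|,|y|<\bar w^{1/4}}\frac{(x\wedge y)^2}{|x-y|^2}z(P_j+x,s)z(P_j+y,s)dxdy.\]

{\bf Step 1. $\int_J\mathcal D_j\,ds=o(\bar w)$.} There are at least $c|\log\bar w|$ dyadic numbers in $[\bar w^{1/4},\bar w^{1/8}]$. Since $I_j\leq\bar w$, one of them, $\delta$, satisfies
\begin{equation}\label{good annulus}
\int_J\int_{\delta<r_j<2\delta}r_j^2z\leq\frac{C\bar w}{|\log\bar w|}.
\end{equation}
Let $B:=B_\delta(P_j)$ and $\psi:=r_j^4\chi(r_j/\delta)$. We use (H1) and the first line of \eqref{linearization}, with a constant $\omega$ independent of $\delta$, and estimate each term.
\begin{enumerate}
\item $0\leq\int\psi z\leq4\delta^2\bar w$.
\item $|L\psi|\leq C\delta^2r_j^2$ in $B$, because $L_jr_j^4=0$. Also $|L\psi|\leq Cr_j^2$ for $\delta\leq r_j\leq2\delta$. By \eqref{good annulus}, $\int_J\int z|L\psi|=o(\bar w)$.
\item By \eqref{kernel bound}, the pairs with $\max\{\varrho(x),\varrho(y)\}\geq\delta$ contribute at most $CM_1M_2/\delta\leq C\bar w^{5/4}$ to the integral of $|\Gamma|$.
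\item If $x\in B$ and $y\in B_\delta(P_k)$ with $k\neq j$, then
\[\Gamma=\nabla\psi(x)\cdot[K(x-y)-K(x-P_k)]=O(\varrho(x)^3\varrho(y)).\]
These pairs contribute $O(\bar w^{3/2})$. If both points lie in $\bigcup_{k\neq j}B_\delta(P_k)$, then $\Gamma=0$.
\item By \eqref{quartic},
\[-\frac1{4\pi}\iint_{B\times B}\Gamma\,z(x)z(y)\geq\frac2\pi\mathcal D_j-\frac1\pi\Big|\int_B(y-P_j)z\Big|^2,\]
and $|\int_B(y-P_j)z|\leq|\xi_j|+CM_2/\delta\leq C\bar w^{2/3}$.
\end{enumerate}
Integration over $J$ completes Step 1.

{\bf Step 2.} Suppose the proposition fails. Then there are $\eta>0$ and a sequence $z_n,J_n$ with $\bar w_n\to0$ and $\int_{J_n}M_1^2\geq\eta\bar w_n$. Since $M_1^2\leq C\bar w_n$, the set of times at which $M_1^2\geq\eta\bar w_n/2$ has measure at least $c\eta$. By Step 1 it contains a time $s_n$, at distance at least $c\eta/2$ from the left end of $J_n$, with $\sum_j\mathcal D_j(s_n)=o(\bar w_n)$. After passing to a subsequence, there is a $j$ for which $\bar w_n^{-1/2}\int_{D_j}r_jz_n(s_n)$ is bounded away from zero. Put
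\[U_n(x,\tau):=\bar w_nz_n\big(P_j+\sqrt{\bar w_n}\,x,\ s_n+\bar w_n\tau\big),\qquad\tau\in[-1,0].\]
By (H1), these functions satisfy the assumptions of Lemma \ref{lem line} along a subsequence. Let $\mu$ be the limit of $U_n(0)dx$.

The second moments of $U_n(0)$ on the rescaled disc $D_j$ are bounded. Hence, by (H2), (H3) and the choice of $j$,
\[\mu(\R^2)=8\pi,\qquad\int x\,d\mu=0,\qquad\int|x|d\mu>0.\]
Since $\mathcal D_j(s_n)=o(\bar w_n)$, we have $x\wedge y=0$ for all $x,y$ in the support of $\mu$. So $\mu$ is supported by a line. By Lemma \ref{lem line} it has an atom of mass $8\pi$, which is then all of $\mu$. As its center of mass is $0$, $\mu=8\pi\delta_0$. This contradicts $\int|x|d\mu>0$.
\end{proof}

\begin{coro}\label{coro core}
On $[s_0,S]$ we have $M_4=o(w)$, and
\begin{gather}
V_j=I_j-4a_j+o(w),\qquad G_j=\frac{d^2}2a_j-I_j+o(w),\label{V and G}\\
V_j(s)=e^{s-S}V_j(S)+o(w(s)).\label{V backward}
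\end{gather}
\end{coro}
\begin{proof}
Since $w(\sigma)\leq e^{|s-\sigma|/8}w(s)$, summing Proposition \ref{prop core} over unit intervals gives
\[\int_{s_0}^Se^{-|s-\sigma|/4}M_1^2(\sigma)d\sigma=o(w(s)).\]
Integrating \eqref{X} forward from $s_0$, we get $M_4=o(w)$. This implies \eqref{V and G}. Integrating \eqref{virial equation} backward from $S$, we get \eqref{V backward}.
\end{proof}

\section{A two point problem in time}\label{sec shooting}

In this section $z$ comes from a solution of \eqref{KS}, and $M=8\pi N+1$. We treat two cases together.
\begin{description}
\item[Case B (blow up)] $w=e^{-\gamma\sqrt s}$ on $\mathcal T:=[s_0,\infty)$, with $s_0$ large. The constant $\gamma>0$ is fixed in the proof of Lemma \ref{lem a priori}. We put $\alpha:=0$ and $\iota:=0$.
\item[Case A (ancient)] $w=e^{\alpha s}$ on $\mathcal T:=[s_0,s_1]$, with $-s_1$ large and $s_0<s_1$ arbitrary. Here $\alpha\in(0,1/8)$ is fixed and is not an eigenvalue of $\mathcal A$. We put $\iota:=1$.
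\end{description}
Constants and $o(1)$ may now depend on $\gamma$ or $\alpha$. Let $E$ be the span of the eigenvectors of $\mathcal A$ with eigenvalue at least $\alpha$, and let $\Pi$ be the orthogonal projection onto $E$. In Case B, $E$ contains the kernel of $\mathcal A$.

\subsection{Initial data}
Let $w_0:=w(s_0)$ and $\theta:=1/(10N)$. Fix a radial function $0\leq g_0\in C_0^\infty(\R^2)$ with $\int g_0=1$ and $\int|x|^2g_0=1/(8\pi)$. For a parameter
\[\zeta=(p,\sigma)\in\mathcal P:=\{p\in E:|p|\leq w_0^{2/3}\}\times[d^2/4,6]^N,\]
let $z_\zeta$ be the maximal solution with
\begin{equation}\label{data}
z_\zeta(y,s_0)=(8\pi+\theta w_0)\sum_j\lambda_j^{-2}g_0\Big(\frac{y-P_j-p_j}{\lambda_j}\Big),\qquad\lambda_j^2:=\sigma_j\theta w_0.
\end{equation}
At $s=s_0$ we have
\begin{equation}\label{initial values}
\begin{gathered}
a_j=\theta w_0+O(w_0^2),\qquad I_j=\sigma_j\theta w_0+O(w_0^{4/3}),\\
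\xi=8\pi p+O(w_0^{5/3}),\qquad M_4=O(w_0^2).
\end{gathered}
\end{equation}
In particular $\cN(s_0)<w_0$ for all $\zeta\in\mathcal P$.

Let $\mathcal U$ be the set of $(S,\zeta)\in\mathcal T\times\operatorname{int}\mathcal P$ such that $z_\zeta$ exists and satisfies $\cN<w$ on $[s_0,S]$. It is relatively open, and the map
\[\Phi(S,\zeta):=\Big(\Pi\xi(S),\ \big(G_j(S)+\iota\theta w(S)\big)_{j=1}^N\Big)\in E\times\R^N\]
is continuous on it. Let $\mathcal Z\subset\mathcal U$ be the zero set of $\Phi$.

\begin{prop}\label{prop shooting}
For every $S\in\mathcal T$ there is a $\zeta$ with $(S,\zeta)\in\mathcal Z$.
\end{prop}

The proof needs two lemmas.

\subsection{A priori estimates}
\begin{lem}\label{lem a priori}
If $(S,\zeta)\in\mathcal Z$, then $\cN\leq\frac34w$ and $G_j\leq0$ on $[s_0,S]$. Moreover $|p|\leq\frac12w_0^{2/3}$ and $d^2/3\leq\sigma_j\leq11/2$.
\end{lem}
\begin{proof}
The inequality $G_j\leq0$ is Lemma \ref{lem G}(2).

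{\bf Step 1. Positions.} Integrate the component of \eqref{position equation} in $E$ backward from $\Pi\xi(S)=0$, and the component in $E^\perp$ forward from $s_0$. In Case A this gives $|\xi|\leq Cw$, since $\alpha$ is not an eigenvalue. In Case B, $w'/w=o(1)$, and we get
\[|\xi(s)|\leq Cw(s)+C\int_s^\infty w\leq C\ell(s)w(s).\]
So (H3) holds and Corollary \ref{coro core} applies. The bound on $p$ follows from \eqref{initial values}.

{\bf Step 2. Second moments.} In Case A, integrating \eqref{mass equation} and using $M_4=o(w)$ gives
\begin{equation}\label{a in case A}
a_j(s)=\theta w_0+o(w(s)).
\end{equation}
By \eqref{V and G}, the terminal condition reads $I_j=\frac{d^2}2a_j+\iota\theta w+o(w)$ at $s=S$. Thus $a_j(S)\geq-o(w(S))$ in both cases: by $I_j\geq0$ in Case B, and by \eqref{a in case A} in Case A. It follows that $V_j(S)\leq(\iota\theta+o(1))w(S)$. Since $e^{s-S}w(S)\leq w(s)$, \eqref{V backward} yields
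\begin{equation}\label{I by a}
0\leq I_j\leq4a_j+(\iota\theta+o(1))w\quad\text{on }[s_0,S].
\end{equation}
In particular $a_j\geq-o(w)$ on $[s_0,S]$, by \eqref{I by a} in Case B and by \eqref{a in case A} in Case A. At $s=s_0$, \eqref{I by a} gives $\sigma_j\leq5+o(1)$, while $G_j(s_0)\leq0$ and \eqref{V and G} give $\sigma_j\geq d^2/2-o(1)$.

{\bf Step 3. Masses.} We claim that
\begin{equation}\label{sum of a}
\sum_ja_j\leq(N\theta+o(1))w.
\end{equation}
With Step 2, this gives $\cN\leq(6N\theta+o(1))w\leq\frac34w$ and finishes the proof.

In Case A the claim follows from \eqref{a in case A}. In Case B, $\ell=\gamma\sqrt s$. Let
\[Z:=A-\frac{\kappa Y}\ell=\sum_ja_j+o(w).\]
We fix $\kappa>0$, depending only on the constants in Lemma \ref{lem three}, so small that the term $-cM_4$ from \eqref{A} absorbs all terms of size $\kappa M_4$ in $Z'$. Then
\[Z'\leq-\frac{8\kappa}\ell\sum_jI_j+\frac C\ell\sqrt w\,M_1+Cw^{3/2}.\]
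By \eqref{V and G} and \eqref{V backward}, $\sum_jI_j\geq4Z-(Ce^{s-S}+o(1))w$. Now choose $\gamma:=\sqrt{32\kappa}$, so that $\ell'=16\kappa/\ell$. We obtain
\[(e^{2\ell}Z)'\leq C\ell'e^\ell\Big(\frac{M_1}{\sqrt w}+e^{s-S}+o(1)\Big).\]
On an interval of length at most $1$, the function $\ell'e^\ell$ varies by a bounded factor, and the integral of $M_1/\sqrt w$ is $o(1)$ by Proposition \ref{prop core}. Moreover $\ell'=o(1)$. So the integral of the right side over $[s_0,s]$ is $o(e^{\ell(s)})$, and
\[Z(s)\leq Z(s_0)\frac{w(s)^2}{w_0^2}+o(w(s))\leq(N\theta+o(1))w(s).\]
This proves \eqref{sum of a}.
\end{proof}

\begin{lem}[No early collapse]\label{lem no collapse}
Let $(S_n,\zeta_n)\in\mathcal Z$, with $\zeta_n\to\zeta$ and $S_n\to S\leq+\infty$. Then $z_\zeta$ does not blow up at any finite time $s_*\leq S$.
\end{lem}
\begin{proof}
Suppose it does. By continuous dependence and Lemma \ref{lem a priori}, $z_\zeta$ satisfies $\cN\leq w$ and $G_j\leq0$ on $[s_0,s_*)$. By Theorem \ref{thm collapse}, its limit at $s_*$ has an atom of mass at least $8\pi$ at some point $q$, and a positive density outside a finite set. Since $M_4\leq w$, $q$ lies in some $D_j$ with $j\geq1$. Then $\lim_{s\to s_*}\int\varphi_qz_\zeta>8\pi$, which contradicts $G_j\leq0$.
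\end{proof}

\subsection{Proof of Proposition \ref{prop shooting}}
By Lemmas \ref{lem a priori} and \ref{lem no collapse}, $\mathcal Z\cap\{S\leq S_1\}$ is a compact subset of $\mathcal U$ for every $S_1\in\mathcal T$. By the homotopy invariance of the Brouwer degree for varying domains, the degree of $\Phi(S,\cdot)$ at $0$ on the slice $\{\zeta:(S,\zeta)\in\mathcal U\}$ is independent of $S$.

At $S=s_0$ the slice is $\operatorname{int}\mathcal P$. By \eqref{initial values} and Lemma \ref{lem G}(1),
\[\Phi(s_0,\zeta)=\Big(8\pi p+O(w_0^{5/3}),\ \big((\tfrac{d^2}2+\iota-\sigma_j)\theta w_0+O(w_0^{4/3})\big)_j\Big).\]
The linear homotopy that removes the error terms has no zero on $\partial\mathcal P$. It ends at an invertible affine map whose zero is inside $\mathcal P$. So the degree is $\pm1$, and every slice contains a zero. \qed

\section{Blow-up and blow-down limits: Proof of Theorems \ref{thm blow up} and \ref{thm ancient}}\label{sec proofs}

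\begin{proof}[Proof of Theorem \ref{thm blow up}]
In Case B, take $(S_n,\zeta_n)\in\mathcal Z$ with $S_n\to+\infty$ and $\zeta_n\to\zeta$. By Lemmas \ref{lem a priori} and \ref{lem no collapse}, $z_\zeta$ exists for all $s\geq s_0$ and satisfies $\cN\leq e^{-\gamma\sqrt s}$. Let $u$ be given by \eqref{variables}. Its mass is $8\pi N+N\theta w_0$, which is less than $8\pi N+\min\{\varepsilon,1\}$ if $s_0$ is large. The bound on $\cN$ gives (iii), and shows that $z_\zeta(y,s)dy\rightharpoonup8\pi\sum_j\delta_{P_j}$ as $s\to+\infty$. This is (ii).

In particular $u$ blows up at the origin at $t=0$. Let $\mu_0$ be the limit measure in Theorem \ref{thm collapse}. By \eqref{symmetrization},
\begin{equation}\label{mass of atom}
\Big|\int\chi\Big(\frac{|x|}{R\sqrt{-t}}\Big)d\mu_0-\int\chi\Big(\frac{|x|}{R\sqrt{-t}}\Big)u(x,t)dx\Big|\leq\frac C{R^2}.
\end{equation}
Letting $t\to0$ and then $R\to+\infty$ gives $\mu_0(\{0\})=8\pi N$. The remaining mass is too small for another blow up point. This proves (i).
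\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ancient}]
{\bf Step 1. The limit.} In Case A, fix $s_1$, take a sequence $s_0\to-\infty$, and apply Proposition \ref{prop shooting} with $S=s_1$. We obtain solutions $z_n$ with masses tending to $8\pi N$, such that
\begin{equation}\label{ancient bounds}
\cN\leq e^{\alpha s},\qquad G_j\leq0,\qquad G_j(s_1)=-\theta e^{\alpha s_1}.
\end{equation}
By Theorem \ref{thm compactness} and a diagonal argument, we may assume $z_n(y,s)dy\rightharpoonup\mu_s$ for all $s<s_1$.

At any time $s'$ the mass of $z_n$ in $D_0$ is at most $2e^{\alpha s'}$. Take $s'$ very negative, and then apply \eqref{symmetrization} to $1-\chi(|x|/R)$ with $R$ large. This shows that no mass is lost at infinity. So $\mu_s(\R^2)=8\pi N$.

{\bf Step 2. $\mu_s$ has no atom.} Suppose $\mu_{s_*}$ has an atom for some $s_*<s_1$. It has mass $8\pi$ and lies in some $D_j$ with $j\geq1$. Since $G_j\leq0$, the regular part of $\mu_{s_*}$ vanishes near this atom. The complement of the atoms is connected, so by the strong maximum principle the regular part vanishes identically. By \eqref{ancient bounds}, $\mu_{s_*}$ then consists of one atom of mass $8\pi$ in each $D_j$.

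Let $q_j=P_j+o(1)$ be the center of mass of $\chi_jz_n$, and put
\[\mathcal E_n:=\int\Big(1-\sum_j\chi_j\Big)z_n+\sum_j\Big(\Big|\int\chi_jz_n-8\pi\Big|+\int\chi_j|y-q_j|^2z_n\Big).\]
We have just shown that $\mathcal E_n(s_*)\to0$.

{\bf Claim.} $|\mathcal E_n'|\leq C\mathcal E_n$ almost everywhere.

By the definitions of $\mathcal E_n$ and $q_j$,
\[\int_{D_0}z_n+|a_j|+\Big|\int_{D_j}(y-q_j)z_n\Big|\leq C\mathcal E_n.\]
The total mass is constant, so \eqref{polynomial} with $f=1$ controls the derivatives of the mass terms. Since $q_j$ minimizes $q\mapsto\int\chi_j|y-q|^2z_n$, the last term may be differentiated with $q_j$ frozen. We use \eqref{polynomial} with $f=|y-q_j|^2$, and write $F_j(y)=F_j(q_j)+O(|y-q_j|)$ in $D_j$. All resulting terms are $O(\mathcal E_n)$, which proves the claim.

By Gronwall's inequality, $\mathcal E_n(s_1)\to0$. Hence $G_j(s_1)\to0$, which contradicts \eqref{ancient bounds}.

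{\bf Step 3.} By Step 2 and Theorem \ref{thm compactness}, the limit is a smooth solution of \eqref{KS} for $t<-e^{-s_1}$. It has mass $8\pi N$ and is positive by the strong maximum principle. By \eqref{ancient bounds}, $\mu_s\rightharpoonup8\pi\sum_j\delta_{P_j}$ as $s\to-\infty$. A translation in time does not change blow-down limits, and gives the required solution on $\R^2\times(-\infty,0]$.
\end{proof}

\section{Boundary blow up points: Proof of Theorem \ref{thm boundary}}\label{sec boundary}

We give the proof for $x_0\in\partial\Omega$. For $x_0\in\Omega$ it is the same, without the change of coordinates and the reflection. Assume that $x_0=0$ and that $\mathbb H$ is the upper half plane. We follow Case B, with $t_0=-e^{-s_0}$. Here $M$ is a bound for twice the total mass, and constants depending on $M$ are written $C_M$.

The estimate in \eqref{symmetrization} is replaced by the following one from \cite{SS}:
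\begin{equation}\label{Neumann Lipschitz}
\Big|\frac d{dt}\int_\Omega\phi u\Big|\leq C_M\|\phi\|_{C^{1,1}}\qquad\text{if }\partial_\nu\phi=0\text{ on }\partial\Omega.
\end{equation}

{\bf Step 1. Flattening the boundary.} Choose a conformal coordinate $\hat x=x+O(|x|^2)$, smooth up to $\partial\Omega$, which maps a neighborhood of $0$ in $\Omega$ onto a half disc $B_{4r}^+$. Then $\Delta_x=\mathfrak c\,\Delta_{\hat x}$, where $\mathfrak c(0)=1$ and the even extension of $\mathfrak c$ is Lipschitz. As in \cite{SS}, the Neumann Green function $\mathcal G$ of $-\Delta+1$ has the form
\[\mathcal G=-\frac1{2\pi}\log|\hat x-\hat x'|-\frac1{2\pi}\log|\hat x-\hat x'^*|+\mathcal R(\hat x,\hat x'),\]
where $*$ denotes reflection. The function $\mathcal R(\cdot,\hat x')$ satisfies the Neumann condition on the flat boundary, and its Laplacian $\mathcal G/\mathfrak c$ is bounded in every $L^p$, $p<\infty$. So its even extension is bounded in $C^{1,1/2}(B_{3r})$, uniformly for $\hat x'\in B_{3r}^+$.

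Push the measure $u\,dx$ forward to the half disc, extend it evenly, and multiply it by $\chi(|\hat x|/r)$. Define $z$ from the resulting density by \eqref{variables}. For $\psi$ supported in $\{|y|\leq re^{s/2}/2\}$, testing \eqref{Neumann} with the even part of $\psi$ gives
\begin{equation}\label{curved identity}
\begin{aligned}
\frac d{ds}\int\psi z={}&\int\Big[\mathfrak c_s\Delta\psi+\Big(\frac y2+f\Big)\cdot\nabla\psi\Big]z\\
&-\frac1{4\pi}\iint K(x-y)\cdot\big[(\mathfrak c_s\nabla\psi)(x)-(\mathfrak c_s\nabla\psi)(y)\big]z(x)z(y).
\end{aligned}
\end{equation}
Here $\mathfrak c_s(y):=\mathfrak c(e^{-s/2}y)$. The vector field $f$ comes from $\mathcal R$ and from the mass removed by the cut-off, and satisfies
\[|f|\leq C_Me^{-s/2},\qquad[f]_{C^{1/2}}\leq C_Me^{-3s/4}.\]

Both $|(\mathfrak c_s-1)\Delta\psi|$ and the Lipschitz constant of $(\mathfrak c_s-1)\nabla\psi$ are at most $Ce^{-s/2}\|\psi\|$. At a given time, a general $\psi$ is the sum of a function supported as above and of a function whose $C^{1,1}$ norm in the variable $\hat x$ is at most $Ce^{-s/2}\|\psi\|$. To the latter we apply \eqref{Neumann Lipschitz}. It follows that the left side in (H1) is at most $C_Me^{-s/2}\|\psi\|$. Since $w=e^{-\gamma\sqrt s}$, (H1) holds if $s_0$ is large.

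{\bf Step 2. Initial data and a lower bound.} The reflection permutes the points $P_j$, and the induced map of $\R^{2N}$ commutes with $\mathcal A$. We restrict $\mathcal P$ to the parameters that are invariant under the reflection. Then \eqref{data} is even. Since $z$ is always even, $\Phi$ takes values in the invariant subspace of $E\times\R^N$.

Let $u(t_0)dx$ be the pull-back to $\Omega$ of the upper half of \eqref{data}, plus $\Lambda\,dx$. The constant $\Lambda\geq1$ is chosen in Step 4. It determines $M$ and then $\gamma$, and $s_0$ is chosen last. The added constant changes the quantities in \eqref{initial values} by at most $C_Me^{-s_0/2}$, so \eqref{initial values} remains true.

{\bf Claim.} If $s_0$ is large, then $u\geq\Lambda/2$ as long as $u$ exists and $t<0$.

For $l\in[\Lambda/2,\Lambda]$ let $k:=(l-u)_+$, which vanishes at $t_0$. Since $\Delta v=v-u\leq v$,
\[\frac12\frac d{dt}\int_\Omega k^2+\int_\Omega|\nabla k|^2=\int_\Omega\Big(lk-\frac{k^2}2\Big)\Delta v\leq\Lambda\int_\Omega kv.\]
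Let $e(l)$ be the space-time measure of $\{u<l\}$, and let $\|\cdot\|_4$ be the space-time $L^4$ norm. By Ladyzhenskaya's inequality and H\"older's inequality,
\[\|k\|_4^2\leq C\Lambda\|k\|_4\|v\|_4\,e(l)^{1/2}.\]
Also $\|v\|_4\leq C_M$, because the mass is bounded. Hence
\[e(l')\leq C_M\Big(\frac\Lambda{l-l'}\Big)^4e(l)^2\qquad\text{for }\Lambda/2\leq l'<l\leq\Lambda.\]
Since $e(\Lambda)\leq|\Omega|e^{-s_0}$ is small, De Giorgi's iteration along $l_n=(1+2^{-n})\Lambda/2$ gives $e(\Lambda/2)=0$. This proves the claim.

{\bf Step 3. Monotonicity.} Under (H2), we prove the following substitute for Lemma \ref{lem G}(2): there is a constant $C_1$, independent of $\Lambda$, such that for $s_0$ large,
\begin{equation}\label{almost monotone}
G_j(S)\leq0\quad\text{implies}\quad G_j(s)\leq C_1e^{-s}\ \text{ on }[s_0,S].
\end{equation}
Assume $G_j(s)\geq0$, and take $q$, $U$ and $I$ as in the proof of that lemma. The proofs of \eqref{centering} and \eqref{gain} did not use the equation, so both still hold. Put $\psi=\varphi_q$ in \eqref{curved identity} and write $\mathfrak c_s=\mathfrak c_s(q)+\tilde{\mathfrak c}$. The terms containing $\mathfrak c_s(q)=1+o(1)$ or $y/2$ contribute at least $5I/d^2$. The other terms are estimated as follows.
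\begin{enumerate}
\item By \eqref{centering} we may replace $f$ by $f-f(q)$. So this term is bounded by $C_Me^{-3s/4}\sqrt I$.
\item In $B_d(q)$, $|\tilde{\mathfrak c}\Delta\varphi_q|+|D(\tilde{\mathfrak c}\nabla\varphi_q)|\leq Ce^{-s/2}|y-q|$, and the mass of $z$ is $8\pi+o(1)$. So the linear term in $\tilde{\mathfrak c}$ and the pairs inside $B_d(q)$ are bounded by $C_0e^{-s/2}\sqrt I$, with $C_0$ independent of $\Lambda$.
\item If $x\in B_d(q)$ and $y\notin B_d(q)$, then $|(\tilde{\mathfrak c}\nabla\varphi_q)(x)|\leq Ce^{-s/2}|x-q|^2|x-y|$. So these pairs are bounded by $C_Me^{-s/2}I$.
\end{enumerate}
For $s_0$ large, it follows that
\[\frac{d^2}2\frac d{ds}\int\varphi_qz\geq2I-C_0d^2e^{-s/2}\sqrt I\geq-C_1e^{-s}.\]
Thus $G_j-C_1e^{-s}$ is nondecreasing once it is positive, and \eqref{almost monotone} follows.

{\bf Step 4. Conclusion.} The proof of Lemma \ref{lem a priori} used Lemma \ref{lem G}(2) only for the assertion $G_j\leq0$ and for the lower bound on $\sigma_j$. For the latter, $G_j(s_0)\leq o(w_0)$ is enough. So that lemma holds here, with $G_j\leq C_1e^{-s}$ in place of $G_j\leq0$.

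Next we locate the possible blow up points. Fix $r_0>0$ so that $\Lambda\,dx$ has mass at most $1$ in every disc of radius $2r_0$. Apply \eqref{Neumann Lipschitz} to cut-off functions satisfying the Neumann condition. For $s_0$ large, as long as $u$ exists and $t<0$, we obtain
\begin{equation}\label{local masses}
\int_{\Omega\cap B_{r_0}}u\leq4\pi N+2,\qquad\int_{\Omega\cap B_{r_0/4}(x)}u\leq2\quad\text{if }|x|\geq r_0.
\end{equation}

Suppose, in the situation of Lemma \ref{lem no collapse}, that the limit solution blows up at a finite time $s_*\leq S$. The parts of $\Omega$ corresponding to the discs $B_{d/2}(P_j)$ carry mass $4\pi N-o(1)$. By \eqref{local masses} and Theorem \ref{thm collapse}, all blow up points lie in their closures. After reflection, the limit of $z$ at $s_*$ has an atom of mass at least $8\pi$ at a point $q\in D_j$. By Step 2, $z\geq\Lambda e^{-s}/4$ in $B_d(q)$. Hence
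\[\liminf_{s\to s_*}G_j(s)\geq\frac{\pi d^4}{24}\Lambda e^{-s_*}.\]
We fix $\Lambda$ so that $\pi d^4\Lambda>24C_1$. Then this contradicts $G_j\leq C_1e^{-s}$, and Lemma \ref{lem no collapse} holds as well.

The degree argument of Proposition \ref{prop shooting} now applies in the invariant subspace. Letting $S\to+\infty$ as in Section \ref{sec proofs}, we obtain a solution on $\Omega\times(t_0,0)$ with $\cN\leq e^{-\gamma\sqrt s}$. Thus $z(y,s)dy\rightharpoonup8\pi\sum_j\delta_{P_j}$. Since $z$ is even and $\hat x=x+O(|x|^2)$, restriction to $\mathbb H$ gives the convergence stated in Theorem \ref{thm boundary}. The argument of \eqref{mass of atom}, with $|\hat x|$ in place of $|x|$ and \eqref{Neumann Lipschitz} in place of \eqref{symmetrization}, shows that the mass concentrating at $x_0$ is $4\pi N$. By \eqref{local masses}, there is no other blow up point. \qed

\end{document}
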